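\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{question}{Question}[section]
\newtheorem{problem}{Problem}[section]
\numberwithin{equation}{section}
\def\rd{\,\mathrm d}
\def\P{\mathcal P}
\def\F{\mathcal F}
\def\S{\mathcal S}
\def\G{\mathsf G}
\def\e{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ad}{Ad}

\title{Uniqueness of equilibrium states from exponential mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dong and Qiao obtain equilibrium states for certain exponentially mixing diffeomorphisms as accumulation points of a geometric construction. We prove that if the volume is exponentially mixing and the center-stable direction grows at most polynomially, then every H\"older potential that differs from the geometric potential by a function of small oscillation has a unique equilibrium state. This state is Bernoulli, has polynomial decay of correlations and depends differentiably on the potential. The geometric construction converges to it without time averaging. The potential may vary along the center, and the center may have any dimension. The results apply to all ergodic automorphisms of tori and nilmanifolds, and to all partially hyperbolic translations on irreducible finite volume quotients of semisimple Lie groups with finite center and no compact factors, including $\mathrm{SL}_d(\mathbb R)/\mathrm{SL}_d(\mathbb Z)$.
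\end{abstract}

\maketitle

\section{Introduction}

A transitive Anosov diffeomorphism has exactly one equilibrium state for each H\"older potential. When a neutral center direction is present, much less is known, even for algebraic systems: the general uniqueness theorems require the Birkhoff sums of the potential to vary boundedly along the center. The purpose of this paper is to remove that requirement for potentials of small oscillation, using exponential mixing of the volume.

\subsection{Some history}

\subsubsection{Hyperbolicity and specification}
Sinai \cite{Si72} defined Gibbs measures by weighting a reference measure with two-sided Birkhoff sums and passing to the limit. For uniformly hyperbolic systems, uniqueness of equilibrium states follows from Markov partitions \cite{Si72,Bo75} or from specification \cite{Bo74}. Climenhaga and Thompson \cite{CT16} extended the second method to systems in which the obstructions to expansivity and specification have small pressure. For expansive systems, Pavlov \cite{Pa} allowed gaps and distortion of size $o(\log n)$ for orbit segments of length $n$.

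\subsubsection{Neutral center}
In the algebraic setting, the maximal entropy property of Haar measure goes back to Berg \cite{Be69} and to Margulis and Tomanov \cite{MT94}. Spatzier and Visscher \cite{SV18} proved uniqueness for certain frame flows and potentials constant on the fibers. Climenhaga, Pesin and Zelerowicz \cite{CPZ} treated Lyapunov stable systems and potentials with the Bowen property. Carrasco and Rodriguez Hertz \cite{CR} obtained uniqueness and the Bernoulli property for center isometries with minimal strong foliations, when the potential is geometric or constant along the center.

\subsubsection{Geometric construction}
Parmenter and Pollicott \cite{PP22} constructed equilibrium states by averaging the pushforwards of a weighted volume on an unstable disk. Dong and Qiao \cite{DQ} extended this to exponentially mixing systems with subexponential growth along the center-stable foliation. For a continuous potential, they show that all accumulation points of the averages are equilibrium states.

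\subsection{Motivations of our work}

The Bowen property is very restrictive when the center is neutral. For a nonhyperbolic ergodic toral automorphism it fails whenever the potential has a strict local maximum at the origin, since there are orbits that circle the origin at any small distance. So the uniqueness results above do not cover any open set of H\"older potentials for such a map.

\begin{question}\label{q1}
Are the equilibrium states constructed in \cite{DQ} for exponentially mixing systems unique? What are their statistical properties?
\end{question}

\begin{question}\label{q2}
Does the construction converge? Does it also give a continuous family of conformal measures on the unstable leaves?
\end{question}

Carrasco and Rodriguez Hertz ask in \cite{CR} which conditions guarantee such a family for a center isometry. They also give an example in which there is none.

\subsection{Main results}

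We consider the following conditions.
\begin{itemize}
\item[{\bf (C1)}] Either
\begin{itemize}
\item[(a)] $f$ is a $C^2$ diffeomorphism of a closed connected Riemannian manifold $M$ preserving the volume $m$; or
\item[(b)] $M=\G/\Gamma$, where $\Gamma$ is a lattice, not necessarily cocompact, in a connected Lie group $\G$ with a right-invariant metric, $m$ is the volume, and $f(g\Gamma)=g_0\Theta(g)\Gamma$ for an automorphism $\Theta$ with $\Theta(\Gamma)=\Gamma$.
\end{itemize}
We scale the metric so that $m(M)=1$.
\item[{\bf (C2)}] There is a continuous invariant splitting $TM=E^{cs}\oplus E^u$ with $E^u\neq0$, right-invariant in case (b), and there are $C_0,\kappa\ge1$ and $\gamma>0$ such that
\[
\|Df^{-n}|E^u\|\le C_0e^{-\gamma n},\qquad \|Df^n|E^{cs}\|\le C_0n^\kappa\qquad(n\ge1).
\]
\item[{\bf (C3)}] The volume is exponentially mixing: for locally Lipschitz $u,v$ and $n\geq 1$,
\[
|m(u\cdot v\circ f^n)-m(u)m(v)|\le C_0e^{-\gamma n}\S(u)\S(v),
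\]
where $\S(u):=\|u\|_{L^2}+\|\nabla u\|_{L^2}$.
\end{itemize}
The usual definitions of exponential mixing imply {\bf (C3)}; see Lemma \ref{mixlemma}. We do not assume that $E^{cs}$ is integrable.

Let $C^\alpha$ be the space of bounded $\alpha$-H\"older functions, with norm $\|\cdot\|_\alpha$. Write $\osc\psi=\sup\psi-\inf\psi$, $S_n\psi=\sum_{k=0}^{n-1}\psi\circ f^k$ and $\Phi^u=-\log|\det(Df|E^u)|$. The pressure $P(\phi)$ is the supremum of $h_\nu(f)+\nu(\phi)$ over invariant Borel probability measures $\nu$. An equilibrium state is a measure attaining it.

\begin{theorem}\label{main}
Let $f$ satisfy {\bf (C1)}--{\bf (C3)}. There is $c=c(f)>0$ with the following property. Let $0<\alpha\le1$, $p\ge5$ and $\phi=\Phi^u+\psi$, where $\psi\in C^\alpha$ and $\osc\psi<c\alpha/p$. Then:
\begin{enumerate}
\item $\phi$ has exactly one equilibrium state $\mu=\mu_\phi$. It is the weak limit of the probability measures proportional to $\exp\big(\sum_{k=-n}^{n-1}\psi\circ f^k\big)\,m$.
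\item $\mu$ has full support and $(f,\mu)$ is Bernoulli.
\item For $g_1,g_2\in C^\alpha$ and $n\geq1$,
\[
|\Cov_\mu(g_1,g_2\circ f^n)|\le Cn^{1-p}\|g_1\|_\alpha\|g_2\|_\alpha .
\]
Every $g\in C^\alpha$ satisfies the central limit theorem, with possibly zero variance.
\item For $g,g_1\in C^\alpha$, the function $t\mapsto P(\phi+tg)$ is $C^2$ near $0$, and
\[
\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}\mu_{\phi+tg}(g_1)=\sum_{k\in\mathbb Z}\Cov_\mu(g_1,g\circ f^k).
\]
\end{enumerate}
\end{theorem}

The H\"older norm of $\psi$ may be arbitrarily large. Theorem \ref{main} answers Question \ref{q1} for these systems and potentials, and the next result answers Question \ref{q2}. Let $\lambda$ denote the volume on unstable leaves.

\begin{theorem}\label{disks}
Let $f$ satisfy {\bf (C1)}--{\bf (C3)}. There is $c'=c'(f)>0$ such that the following hold for $\phi=\Phi^u+\psi$ with $\psi\in C^\alpha$ and $\osc\psi<c'\alpha^2$.
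\begin{enumerate}
\item Given any $x\in M$ and $r>0$, let $\lambda_n$ be the probability measure on $W^u(x,r)$ proportional to $e^{S_n\psi}\lambda$. There is $C>0$ such that
\[
|f^k_*\lambda_n(g)-\mu_\phi(g)|\le Cn^{-1}\|g\|_\alpha\qquad\text{for }\sqrt n\le k\le n-\sqrt n .
\]
In particular, $\frac1n\sum_{k=0}^{n-1}f^k_*\lambda_n\to\mu_\phi$.
\item On every leaf $W^u(x)$, the measures $e^{S_n\psi}\lambda/m(e^{S_n\psi})$ converge to a fully supported Radon measure $\mu^u_x$. This family is continuous in $x$, and
\[
\mu^u_{fx}=f_*\big(e^{P(\phi)-\phi}\mu^u_x\big).
\]
\end{enumerate}
\end{theorem}

For affine maps $\Phi^u$ is constant, so the only restriction is on $\osc\phi$.

\begin{theorem}\label{homog}
Let $f$ be one of the following:
\begin{enumerate}
\item an ergodic automorphism of a torus or of a compact nilmanifold;
\item the translation by $g_0$ on $\G/\Gamma$, where $\G$ is connected and semisimple with finite center and no compact factors, $\Gamma$ is an irreducible lattice, and $\Ad g_0$ has an eigenvalue of modulus different from $1$.
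\end{enumerate}
Then $f$ satisfies {\bf (C1)}--{\bf (C3)}. In particular, there is $c>0$ such that every $\phi\in C^\alpha$ with $\osc\phi<c\alpha$ has a unique equilibrium state, and this state is Bernoulli.
\end{theorem}

When $\G/\Gamma$ is not compact, existence is also part of the assertion. Nonalgebraic examples for Theorems \ref{main} and \ref{disks} are the time-one maps of smooth contact Anosov flows, by \cite{Liv04}, and their products.

\subsection{Comparison with other works}

Unlike \cite{SV18,CPZ,CR}, we impose no condition on the potential along the center, and we allow Jordan blocks in the center. For geodesic flows on noncompact negatively curved manifolds there is a developed theory \cite{PPS}, based on the boundary at infinity. We know of no earlier counterpart of Theorem \ref{homog}(2) in higher rank. On the other hand, the existence results of \cite{DQ} allow all continuous potentials, subexponential growth and some nonuniformly hyperbolic maps. We do not claim uniqueness in that generality.

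The proof rests on a comparison of two powers of $n$. Under the volume, the past and a future of polynomial length are almost independent after a gap of $O(\log n)$ steps. Erasing the potential during such a gap changes the weights by a factor $K\le n^{O(\osc\psi)}$. An orbit segment of length $n$ has about $n/\log n$ places for a gap, which is much more than $K$. We turn this into a cancellation identity on $M\times M$.

Several ingredients have earlier sources. The limit in Theorem \ref{main}(1) is Sinai's construction. Passing from mixing to unstable disks by thickening is Margulis's method, made effective in \cite{KM96} and used in \cite{DQ}. Finite-time center-stable holonomies are a main tool in \cite{DKR}. Splitting a constant off the weights is a form of Doeblin's argument, and logarithmic thresholds for uniqueness appear in \cite{Be87,Pa}. The entropy estimates follow Katok \cite{Ka80} and Misiurewicz \cite{Mi76}. The new steps are Propositions \ref{decouple} and \ref{gibbs}, which need no coding, expansivity or compactness.

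\subsection{Further problems}

\begin{problem}
Can polynomial growth in {\bf (C2)} be replaced by subexponential growth?
\end{problem}

Our decay exponent is of order $\alpha/\osc\psi$, and we do not know whether it is optimal.

\begin{problem}
In Theorem \ref{homog}, are the equilibrium states exponentially mixing? Is the pressure analytic?
\end{problem}

\subsection*{Structure of this paper}
Section \ref{prelim} collects standard facts. Sections \ref{secvol} and \ref{secgibbs} prove decoupling estimates for the volume and for weighted volumes. Theorems \ref{main}, \ref{disks} and \ref{homog} are proved in Sections \ref{secmain}, \ref{secdisks} and \ref{secapp}.

\section{Preliminaries}\label{prelim}

Let $\widetilde M$ be the universal cover in case (a) and $\G$ in case (b). It has bounded geometry. Unstable leaves, their metric $d^u$ and their balls $W^u(x,r)$ are taken in $\widetilde M$. Functions and measures on $M$ are identified with their periodic lifts, and a finite measure on a leaf is viewed on $M$ by projection. Put $d_0=\dim M$ and $d_u=\dim E^u$.

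\subsection{Entropy}

Let $B(x,n,\e)=\{y: d(f^kx,f^ky)<\e\text{ for }0\le k<n\}$. For a partition $\xi$, let $\xi_0^{n-1}=\bigvee_{k=0}^{n-1}f^{-k}\xi$. We need the half of Katok's entropy formula that does not use compactness.

\begin{lemma}[\cite{Ka80}]\label{katok}
Let $\nu$ be ergodic and $h<h_\nu(f)$. For small $\e$ and large $n$, every set of $\nu$-measure at least $1/2$ contains an $(n,\e)$-separated set with at least $e^{nh}$ points.
\end{lemma}

\begin{proof}
Take a finite partition $\xi$ with $h':=h_\nu(f,\xi)>h$, and a small $\eta>0$. Choose compact subsets of the atoms whose union $Y$ has measure greater than $1-\eta$. Let $2\e$ be less than their mutual distances. Call $x$ good if at most $\eta n$ of its first $n$ iterates lie outside $Y$ and $\nu(\xi_0^{n-1}(x))\le e^{-n(h'-\eta)}$. For large $n$, the good points have measure at least $3/4$.

The $\xi$-names of two good points in one ball $B(z,n,\e)$ differ in at most $2\eta n$ places. If $\eta$ is small, the good part of such a ball therefore has measure at most $e^{-nh}/4$. A maximal separated subset is spanning, and the lemma follows.
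\end{proof}

\subsection{Partial hyperbolicity}

Define
\[
A_rG(x)=\frac1{v_u\,r^{d_u}}\int_{W^u(x,r)}G\rd\lambda ,
\]
where $v_u$ is the volume of the unit ball in $\mathbb R^{d_u}$. There are a small $r_0>0$ and $\theta\in(0,1]$ for which the following hold.
\begin{itemize}
\item[(U1)] In normal coordinates at $x$, the local leaf of a nearby point $x'$ is the graph of a function $\zeta_{x'}$ over the $4r_0$-ball of $E^u_x$, with $\|\zeta_{x'}\|_{C^2}\le C$ and $\|\zeta_x-\zeta_{x'}\|_{C^1}\le Cd(x,x')^\theta$. The function $\Phi^u$ is $\theta$-H\"older, and Lipschitz along leaves.
\item[(U2)] Let $D$ be a $C^2$ disk with tangent spaces close to $E^u$ and bounded second fundamental form. Then the second fundamental forms of the disks $f^nD$, $n\ge0$, are uniformly bounded. Also $|Df^jv|\le C|Df^nv|$ for $v\in TD$ and $0\le j\le n$.
\item[(U3)] For $r\le r_0$ and $F,G\ge0$,
\[
A_r1=1+O(r),\qquad m(F\cdot A_rG)=(1+O(r))\,m(G\cdot A_rF).
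\]
\end{itemize}
In case (a), see \cite{HPS,PSW} for (U1). Property (U3) holds because the conditional measures of $m$ on unstable leaves have uniformly log-Lipschitz densities \cite[Chapter 11]{BDV}. In case (b), the leaves are the orbits of a nilpotent group preserving $m$, and both properties are immediate. Property (U2) follows from cone invariance and the estimate $|\mathrm{II}_{f^qD}|\le Cq^\kappa e^{-2\gamma q}|\mathrm{II}_D|+C_q$, used with one large $q$.

\subsection{Exponential mixing}

\begin{lemma}\label{mixlemma}
Condition {\bf (C3)} follows from exponential decay of correlations in a $C^\ell$ norm in case (a), or in an $L^2$ Sobolev norm of any order in case (b). If $f$ satisfies {\bf (C1)}--{\bf (C3)}, then so does $f\times f$.
\end{lemma}

\begin{proof}
Smooth $u$ by the heat kernel in case (a) and by convolution in case (b). This gives $u_\e$ with $\|u-u_\e\|_{L^2}\le C\e\S(u)$, whose higher norm is at most $\e^{-C}\|u\|_{L^2}$. Do the same for $v$, and take $\e=e^{-\gamma'n}$ with $\gamma'$ small.

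For the product, only {\bf (C3)} needs checking. Apply it in the first variable with the second one fixed, and then to the marginals in the second variable. Both errors are bounded by the Cauchy--Schwarz inequality.
\end{proof}

\section{Decoupling the past and the future}\label{secvol}

Constants in this section depend only on $f$. Fix $\tau\geq1$ larger than the exponential volume growth rate of $\widetilde M$. For a finite measure $\sigma$ on $M$ and a function $F\geq0$, put
\[
R_*\sigma(x)=\int_{\widetilde M}e^{-\tau d(x,y)}\rd\sigma(y)=\int_Mk_*(x,y)\rd\sigma(y),\qquad N(F)=\|R_*F\|_{L^2}.
\]
Here and below $F$ is identified with the measure $Fm$. The kernel $k_*$ is symmetric, $\log k_*$ is $\tau$-Lipschitz in each variable, and $C^{-1}\le R_*1\le C$. Hence $R_*$ is bounded on $L^2$, and $k_*(x,y)\le C/m(B(x,1))$. The quantity $N(F)$ is increasing in $F$, and
\begin{equation}\label{Nprop}
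\begin{gathered}
C^{-1}m(F)\le N(F)\le C\|F\|_{L^2},\qquad N(A_rF)\le CN(F),\\
N(F)\le m(\omega F),\qquad\text{where }\omega(x):=\|k_*(x,\cdot)\|_{L^2}.
\end{gathered}
\end{equation}
The bound for $A_r$ uses (U3), and the last bound is Minkowski's inequality. Note that $\log\omega$ is Lipschitz. On $M\times M$ we use $2\tau$ in place of $\tau$, so that $N(F\otimes F')\le N(F)N(F')$. If $M$ is compact, then $N(F)$ is comparable to $m(F)$; the role of $N$ is to control the cusps.

\begin{definition}
Fix $0<\alpha\le1$ and let $H\ge1$. The class $\P(H)$ of {\bf past functions} consists of the Borel functions $F>0$ such that
\[
|\log F(y)-\log F(z)|\le H\,d^u(y,z)^\alpha\quad\text{whenever }d^u(y,z)\le1.
\]
The class $\F(H)$ of {\bf future functions} is defined in the same way, with $d^u(y,z)$ replaced by $\max_{0\le k\le H}d(f^ky,f^kz)$.
\end{definition}

\begin{proposition}\label{decouple}
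There is $B=B(f)$ such that for large $H$, all $F\in\P(H)$ and $G\in\F(H)$ with $N(F),N(G)<\infty$, and all integers $\ell$ with $\alpha^{-1}B\log H\le\ell\le H$,
\[
|m(F\cdot G\circ f^\ell)-m(F)m(G)|\le H^{-1}N(F)N(G).
\]
\end{proposition}

The H\"older norms of $F$ and $G$ may be exponentially large in $H$, so {\bf (C3)} cannot be applied directly. We first prove two auxiliary lemmas. For nonnegative functions, write $G\prec_sG'$ if
\[
G(y)\le G'(z)\quad\text{whenever }d(f^ky,f^kz)\le s\text{ for all }0\le k\le1/s .
\]
This relation persists when $s$ decreases.

\begin{lemma}\label{holonomy}
There is $\beta\ge2$ such that for small $s$, if $r\le r_0$, $d(x,x')\le s^\beta$ and $G\prec_sG'$, then
\[
\int_{W^u(x,r)}G\rd\lambda\le(1+s)\int_{W^u(x',r+s)}G'\rd\lambda .
\]
\end{lemma}

\begin{proof}
Put $n=\lfloor1/s\rfloor$ and $\eta=s^{\beta\theta}$. For $0\le t\le1$, let $\iota_t$ parametrize the graph $D_t$ of $(1-t)\zeta_x+t\zeta_{x'}$. These disks satisfy (U2), and $|\partial_t\iota_t|\le C\eta$.

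There is a unique vector field $X_t$ on the parameter ball such that, with $Y=\partial_t\iota_t+D\iota_tX_t$, the vector $Df^nY$ is orthogonal to $f^nD_t$. This field is $C^1$. Write $Y=Y^{cs}+Y^T$ with $Y^{cs}\in E^{cs}$ and $Y^T\in TD_t$. Then $Y^{cs}$ is also the $E^{cs}$-component of $\partial_t\iota_t$, so $|Y^{cs}|\le C\eta$. Orthogonality gives $|Df^nY^T|\le|Df^nY^{cs}|$. By {\bf (C2)} and (U2),
\[
|Df^kY|\le Cn^\kappa\eta=:\eta_1\qquad(0\le k\le n).
\]
In particular, $|X_t|\le C\eta_1$.

For large $\beta$, the flow of $X_t$ from time $0$ to time $1$ therefore defines a $C^1$ embedding $h:W^u(x,r)\to D_1$ with $d(f^ky,f^khy)\le\eta_1\le s$ for $0\le k\le n$. It moves the parameter by at most $C\eta_1$, and $D_0,D_1$ are $C\eta$-close in the $C^1$ sense. So its image lies in $W^u(x',r+s)$.

The map $f^nhf^{-n}$ is produced by a normal variation of the disks $f^nD_t$ with speed at most $\eta_1$. These disks have bounded mean curvature. By the first variation formula, the Jacobian of this map is $e^{O(\eta_1)}$. Since $D_0$ and $D_1$ lie in unstable leaves,
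\[
|\log\operatorname{Jac}h(y)|\le C\eta_1+|S_n\Phi^u(hy)-S_n\Phi^u(y)|\le Cn\eta_1^\theta\le s/2
\]
for large $\beta$. Now use $G\le G'\circ h$ and change variables.
\end{proof}

We write $X\lesssim Y$ for $X\le(1+Cs)Y$. Define the symmetric mollifier
\[
R_\e\sigma(x)=c_0\,\e^{-d_0-1}\int_{\widetilde M}(\e-d(x,y))_+\rd\sigma(y),
\]
with $c_0$ chosen so that $R_\e1=1+O(\e)$. Directly from the definition,
\begin{gather}
R_\e\sigma+|\nabla R_\e\sigma|\le C\e^{-d_0-1}R_*\sigma,\label{grad}\\
R_{(1-s)\e}\sigma(y)\lesssim R_\e\sigma(z)\lesssim R_{(1+s)\e}\sigma(y)\qquad\text{if }d(y,z)\le s\e.\label{sandwich}
\end{gather}
Apply Lemma \ref{holonomy} at scale $t$ and average over one of the two base points. If $G\prec_tG'$, $t/s\le r\le2s$ and $\e=t^\beta$, this gives
\begin{equation}\label{AR}
A_rG\lesssim R_\e A_{r+t}G',\qquad R_\e A_{r-t}G\lesssim A_rG'.
\end{equation}

\begin{lemma}\label{smoothing}
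There is $B_1>0$ with the following property. For small $s$ and each finite measure $\sigma$, there are locally Lipschitz functions $0\le\sigma^-\le\sigma^+$, increasing in $\sigma$, such that
\[
m(\sigma^\pm)=(1+O(s))\sigma(M),\qquad\sigma^\pm+|\nabla\sigma^\pm|\le s^{-B_1}R_*\sigma,
\]
and, whenever $G\prec_sG'$,
\[
\sigma(A_sG)\le m(\sigma^+G'),\qquad m(\sigma^-G)\le\sigma(A_sG').
\]
\end{lemma}

\begin{proof}
Put $t_1=s^2$, $\e_1=t_1^\beta$, $t_2=s\e_1$ and $\e_2=t_2^\beta$. With a large constant $C$, define
\[
\sigma^\pm=(1\pm Cs)\,R_{\e_2}A_{s\pm(t_1+t_2)}R_{(1\pm s)\e_1}\sigma .
\]
The monotonicity properties are clear. The estimates for the mass and the gradient follow from (U3), \eqref{grad} and the Lipschitz continuity of $\log R_*\sigma$. By \eqref{AR} and (U3),
\[
\sigma(A_sG)\lesssim\sigma(R_{\e_1}A_{s+t_1}G')\lesssim m(G'\cdot A_{s+t_1}R_{\e_1}\sigma).
\]
By \eqref{sandwich}, $R_{\e_1}\sigma\prec_{t_2}(1+O(s))R_{(1+s)\e_1}\sigma$. A second use of \eqref{AR} gives
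\[
A_{s+t_1}R_{\e_1}\sigma\lesssim R_{\e_2}A_{s+t_1+t_2}R_{(1+s)\e_1}\sigma ,
\]
which proves the first inequality. In the same way,
\begin{align*}
m(G\cdot R_{\e_2}A_{s-t_1-t_2}R_{(1-s)\e_1}\sigma)&\lesssim m(G\cdot A_{s-t_1}R_{\e_1}\sigma)\\
&\lesssim\sigma(R_{\e_1}A_{s-t_1}G)\lesssim\sigma(A_sG').\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{decouple}]
Put $s=H^{-3/\alpha}$, $\e=s^{2\beta}$ and $t=s\e$. In this proof, $\lesssim$ and $\approx$ allow a factor $1+O(H^{-2})$. We have $G\prec_se^{H^{-2}}G$. The functions $F$ and $F\circ f^{-\ell}$ are constant up to such a factor on unstable balls of radius $s$. By (U3),
\[
m(F\cdot G\circ f^\ell)=m(F\circ f^{-\ell}\cdot G)\approx m\big(F\cdot(A_sG)\circ f^\ell\big).
\]
Define
\[
G_1^\pm=R_\e A_{s\pm s^2}G,\qquad G_2^\pm=R_{(1\pm s)\e}A_{s\pm s^2}G.
\]
By \eqref{AR}, $G_1^-\lesssim A_sG\lesssim G_1^+$. By (U3) again,
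\[
m(F\cdot G_1^\pm\circ f^\ell)\approx m\big(F\cdot A_t(G_1^\pm\circ f^\ell)\big).
\]
Since $\ell\le1/t$, \eqref{sandwich} gives
\[
G_1^+\circ f^\ell\prec_t(1+Cs)G_2^+\circ f^\ell,\qquad G_2^-\circ f^\ell\prec_t(1+Cs)G_1^-\circ f^\ell.
\]
Apply Lemma \ref{smoothing} at scale $t$ to $\sigma=Fm$. Altogether,
\[
m(\sigma^-\cdot G_2^-\circ f^\ell)\lesssim m(F\cdot G\circ f^\ell)\lesssim m(\sigma^+\cdot G_2^+\circ f^\ell).
\]
Here $m(\sigma^\pm)\approx m(F)$ and $m(G_2^\pm)\approx m(G)$. Moreover, by \eqref{Nprop} and \eqref{grad},
\[
\S(\sigma^\pm)\S(G_2^\pm)\le Ct^{-B_1}\e^{-d_0-1}N(F)N(G).
\]
The coefficient is at most a fixed power of $1/s$. If $B$ is large, {\bf (C3)} now gives
\[
|m(F\cdot G\circ f^\ell)-m(F)m(G)|\le CH^{-2}\big(m(F)m(G)+N(F)N(G)\big).
\]
The proposition follows from \eqref{Nprop}.
\end{proof}

\section{Decoupling for weighted volumes}\label{secgibbs}

Fix $B$ so that Proposition \ref{decouple} holds for both $f$ and $f\times f$, and set $c=1/(300B)$. Let $\psi,\alpha,p$ be as in Theorem \ref{main}. After adding a constant, we may assume that $0\le\psi\le c\alpha/p$. From now on, constants and the meaning of ``large $n$'' may also depend on $\alpha$, $p$ and an upper bound for $\|\psi\|_\alpha$.

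For a finite interval $I\subset\mathbb Z$, put
\[
w_I=\exp\sum_{k\in I}\psi\circ f^k,\qquad Z_{|I|}=m(w_I),\qquad\nu_I=Z_{|I|}^{-1}w_I\,m.
\]
Write $\Cov_I$ for covariance under $\nu_I$. The sequence $Z_j\ge1$ is nondecreasing, and $f^k_*\nu_I=\nu_{I-k}$. Given a large $n$, we use the parameters
\[
H=n^{p+3},\qquad L=\lceil\alpha^{-1}B\log H\rceil,\qquad K=e^{4Lc\alpha/p}.
\]
The choice of $c$ gives
\begin{equation}\label{K}
K\le n^{1/30},\qquad\text{and}\qquad 1\le w_J\le K\quad\text{if }|J|\le4L.
\end{equation}

For $j\ge1$ we have $w_{[-j,0)}\in\P(C)$ and $w_{[0,j)}\in\F(Cj)$. Composition with $f^{-j}$ maps $\P(H')$ into $\P(CH')$, and composition with $f^j$ maps $\F(H')$ into $\F(H'+j)$. The parameters add under products, and each class is closed under sums. By these rules, all functions to which we apply Proposition \ref{decouple} below lie in $\P(H)$ or $\F(H)$.

\begin{lemma}\label{flat}
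For large $n$, the following hold.
\begin{enumerate}
\item If $j\ge0$ and $0\le j'\le n^p$, then
\[
N(w_{[-j,0)})\le CKZ_j,\qquad N(w_{[0,j')})\le CKZ_{j'},\qquad Z_jZ_{j'}\le2KZ_{j+j'}.
\]
\item For bounded $F\in\P(n^{p+1})$ and $G\in\F(n^{p+1})$, put
\[
\mathcal L_jF=(Fw_{[0,j)})\circ f^{-j},\qquad\mathcal L_j^*G=w_{[0,j)}\cdot G\circ f^j.
\]
If $j=0$ or $L\le j\le n$, then
\[
N(\mathcal L_jF)\le CK^3Z_jN(F),\qquad N(\mathcal L^*_jG)\le CK^3Z_jN(G).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By duality, $N(F)$ is the supremum of $m(F\cdot R_*v)$ over $v\ge0$ with $\|v\|_{L^2}=1$. Each such $R_*v$ lies in $\P(\tau)\cap\F(\tau)$ and has $N(R_*v)\le C$. So for $F\in\P(H)$, $G\in\F(H)$ and $L\le\ell\le2L$, Proposition \ref{decouple} gives
\begin{equation}\label{drift}
N(F\circ f^{-\ell})\le Cm(F)+\frac{N(F)}{2K},\qquad N(G\circ f^{\ell})\le Cm(G)+\frac{N(G)}{2K}.
\end{equation}

(1) The first bound is clear for $j<L$. For $j\ge L$ we have $w_{[-j,0)}\le Kw_{[-j+L,0)}\circ f^{-L}$, and hence
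\[
N(w_{[-j,0)})\le CKZ_{j-L}+\tfrac12N(w_{[-j+L,0)}).
\]
The bound follows by induction. The second bound is proved in the same way. For the third, Proposition \ref{decouple} gives
\[
KZ_{j+j'}\ge Z_{j+L+j'}\ge m(w_{[-j,0)}\cdot w_{[0,j')}\circ f^L)\ge(1-CK^2/H)Z_jZ_{j'}.
\]

(2) For $j\ge L$, Proposition \ref{decouple} and (1) give
\[
m(\mathcal L_jF)\le Km(F\cdot w_{[0,j-L)}\circ f^L)\le CK^2Z_jN(F).
\]
The final bound also holds for $j=0$. Take $\ell=j$ if $L\le j\le2L$, and $\ell=L$ if $j>2L$. By \eqref{drift},
\[
N(\mathcal L_jF)\le CKm(\mathcal L_{j-\ell}F)+\tfrac12N(\mathcal L_{j-\ell}F),
\]
and we conclude by induction. For $G$, start from $m(\mathcal L_j^*G)\le Km(w_{[-j+L,0)}\cdot G\circ f^L)$ and argue in the same way.
\end{proof}

The next proposition is the main step of the paper.

\begin{proposition}\label{gibbs}
Let $n$ be large, $j\ge0$, $0\le j'\le n^p$ and $I=[-j,n+j')$. For bounded $F\in\P(n^p)$ and $G\in\F(n^p)$,
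\begin{align}
|\Cov_I(F,G\circ f^n)|&\le n^{-p}\|F\|_\infty\|G\|_\infty,\label{cov1}\\
|\Cov_I(F,G\circ f^n)|&\le n^{-p}\,\nu_{[-j,0)}(\omega F)\,\nu_{[0,j')}(\omega G).\label{cov2}
\end{align}
\end{proposition}

\begin{proof}
We work on $M\times M$ with $\mathbf f=f\times f$ and $\mathbf m=m\times m$. Put $w^-=w_{[-j,0)}$, $w^+=w_{[0,j')}$ and
\[
\mathbf F=Fw^-\otimes w^-,\qquad\mathbf G=Gw^+\otimes w^+,\qquad\mathbf G'=w^+\otimes Gw^+.
\]
Divide $[0,n)$ into $q\ge n/(2L)$ consecutive intervals $J_i=[t_{i-1},t_i)$ with lengths in $[L,2L]$. Set $\mathbf W_i=w_{J_i}\otimes w_{J_i}$, so that $1\le\mathbf W_i\le K$. Then
\begin{equation}\label{double}
Z_{|I|}^2\Cov_I(F,G\circ f^n)=\int\mathbf F\cdot\prod_{i=1}^q\mathbf W_i\cdot(\mathbf G-\mathbf G')\circ\mathbf f^n\rd\mathbf m .
\end{equation}
Let $\mathbf V_i=\mathbf W_i-\frac12$. Then $0<\mathbf V_i\le(1-\frac1{2K})\mathbf W_i$, and $\log\mathbf V_i$ is a $2$-Lipschitz function of $\log\mathbf W_i$. Insert into \eqref{double} the telescoping identity
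\begin{equation}\label{tele}
\prod_{l=1}^q\mathbf W_l=\prod_{l=1}^q\mathbf V_l+\frac12\sum_{i=1}^q\ \prod_{l<i}\mathbf V_l\prod_{l>i}\mathbf W_l.
\end{equation}

The $i$-th summand carries no weight on $J_i$. Its contribution is
\[
\frac12\int\mathbf F_i\cdot(\mathbf G_i-\mathbf G_i')\circ\mathbf f^{|J_i|}\rd\mathbf m,
\]
where
\begin{gather*}
\mathbf F_i=\Big(\mathbf F\prod_{l<i}\mathbf V_l\Big)\circ\mathbf f^{-t_{i-1}}\le\mathcal L_{t_{i-1}}(Fw^-)\otimes\mathcal L_{t_{i-1}}w^-,\\
\mathbf G_i=\mathcal L^*_{n-t_i}(Gw^+)\otimes\mathcal L^*_{n-t_i}w^+,
\end{gather*}
and $\mathbf G_i'$ is $\mathbf G_i$ with the two coordinates exchanged. For $\mathbf f$, the function $\mathbf F_i$ lies in $\P(Cn^p)$, by the $2$-Lipschitz property. The functions $\mathbf G_i,\mathbf G_i'$ lie in $\F(Cn^p)$. Since $\mathbf m(\mathbf G_i)=\mathbf m(\mathbf G_i')$, the main terms in Proposition \ref{decouple} cancel. The contribution is therefore at most $H^{-1}N(\mathbf F_i)N(\mathbf G_i)$ in absolute value.

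Put $Q=N(Fw^-)N(w^-)N(Gw^+)N(w^+)$. Lemma \ref{flat} gives
\[
N(\mathbf F_i)N(\mathbf G_i)\le CK^{12}(Z_{t_{i-1}}Z_{n-t_i})^2Q\le CK^{14}Z_n^2Q.
\]
The first term of \eqref{tele} is at most $e^{-q/(2K)}K\prod_{l>1}\mathbf W_l$. By Proposition \ref{decouple}, it contributes at most $Ce^{-q/(2K)}KN(\mathbf F_1)N(\mathbf G_1)$ in absolute value. Finally, Lemma \ref{flat}(1) gives
\[
Z_n^2Q\le CK^6Z_{|I|}^2\,\frac{N(Fw^-)}{Z_j}\,\frac{N(Gw^+)}{Z_{j'}}.
\]
Summing the contributions, we obtain
\[
|\Cov_I(F,G\circ f^n)|\le CK^{21}\Big(\frac nH+e^{-n/(4KL)}\Big)\frac{N(Fw^-)}{Z_j}\,\frac{N(Gw^+)}{Z_{j'}}.
\]
By \eqref{K}, the expression in parentheses is $O(n^{-p-2})$. Now \eqref{cov1} follows from Lemma \ref{flat}(1), and \eqref{cov2} from the last inequality in \eqref{Nprop}.
\end{proof}

We also need a rough comparison of $\nu_I$ with $m$.

\begin{lemma}\label{compare}
Let $n$ be large, $I=[0,n)$ or $[-n,n)$, and $0\le u\in C^\alpha$. Then
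\[
K^{-1}\big(m(u)-n^{-p}\|u\|_\alpha\big)\le\nu_I(u)\le K\big(m(u)+n^{-p}\|u\|_\alpha\big).
\]
\end{lemma}

\begin{proof}
Take $I=[-n,n)$. Let $\nu'$ be the probability measure proportional to $w_{[-n,-L)}w_{[L,n)}m$. Then $K^{-1}\nu'\le\nu_I\le K\nu'$. Suppose that $v\ge1$ and $\|v\|_\alpha\le2$. We have $N(vw_{[-n,-L)})\le CK^2Z_{n-L}$. Applying Proposition \ref{decouple} to the gap $[0,L)$ and then to the gap $[-L,0)$ gives
\[
m(w_{[-n,-L)}\,v\,w_{[L,n)})=Z_{n-L}^2\big(m(v)+O(K^3/H)\big).
\]
Use this with $v=1$ and $v=1+u/\|u\|_\alpha$ to get $|\nu'(u)-m(u)|\le n^{-p}\|u\|_\alpha$. For $I=[0,n)$ only the first gap is needed.
\end{proof}

\section{Existence and uniqueness of the equilibrium state}\label{secmain}

In this section we prove Theorem \ref{main}. We abbreviate $\nu_n=\nu_{[0,n)}$.

\subsection{The limit measure}

\begin{lemma}\label{boundary}
Let $n$ be large, and let $F\in\P(n^p)$ and $G\in\F(n^p)$ be bounded.
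\begin{enumerate}
\item If $a\le0$ and $b'\ge b\ge n$, then $|\nu_{[a,b')}(F)-\nu_{[a,b)}(F)|\le Cn^{1-p}\|F\|_\infty$.
\item If $a'\le a\le-n$ and $0\le b\le n^p$, then $|\nu_{[a',b)}(G)-\nu_{[a,b)}(G)|\le Cn^{1-p}\|G\|_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{cov1} with $b$ in place of $n$,
\[
\nu_{[a,b+1)}(F)-\nu_{[a,b)}(F)=\frac{\Cov_{[a,b)}(F,e^\psi\circ f^b)}{\nu_{[a,b)}(e^\psi\circ f^b)}=O(b^{-p}\|F\|_\infty).
\]
Similarly, $|\nu_{[a-1,b)}(G)-\nu_{[a,b)}(G)|$ is at most
\[
|\Cov_{[0,|a|+b)}(e^\psi\circ f^{-1},G\circ f^{|a|})|=O(|a|^{-p}\|G\|_\infty).
\]
Sum these estimates.
\end{proof}

If $\|g\|_\alpha\le1$, then $g+2\in\P(1)\cap\F(1)$. For $a\le-n$ and $b\ge n$, the lemma shows that $\nu_{[a,b)}(g)$, $\nu_{[a,n)}(g)$ and $\nu_{[-n,n)}(g)$ agree up to $O(n^{1-p})$. The probability measures on $M$ form a complete space in the bounded Lipschitz metric. Hence there is a probability measure $\mu$ with
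\begin{equation}\label{limit}
|\nu_{[a,b)}(g)-\mu(g)|\le C\min(|a|,b)^{1-p}\|g\|_\alpha\qquad(a<0<b).
\end{equation}
It is invariant because $f_*\nu_I=\nu_{I-1}$. If $0\le u\in C^\alpha$ is nonzero, then Lemma \ref{compare} gives $\mu(u)\ge\frac12n^{-1/30}m(u)-O(n^{1-p})>0$ for large $n$. So $\mu$ has full support.

Next, for $n\ge1$ and every interval $I=[a,b)\supset[0,n)$,
\begin{equation}\label{decay}
|\Cov_I(g_1,g_2\circ f^n)|\le Cn^{1-p}\|g_1\|_\alpha\|g_2\|_\alpha .
\end{equation}
To see this, we may assume that $n$ is large, $g_i\ge1$ and $\|g_i\|_\alpha\le3$. For $b\le2n$, use \eqref{cov1}. For $b>2n$, shift time by $n$ and apply Lemma \ref{boundary}(1) to $g_1\circ f^{-n}$, $g_2$ and their product, all of which lie in $\P(C)$. This reduces the claim to $b=2n$. Letting $I$ increase to $\mathbb Z$ gives the decay of correlations in Theorem \ref{main}(3).

Let $\nu_I^t$ and $\mu^t$ be the measures built from $\psi+tg$. All our estimates are uniform on bounded ranges of $t$ in which $\osc(\psi+tg)<c\alpha/p$. We have
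\[
\frac{\mathrm d}{\mathrm dt}\nu^t_{[-n,n)}(g_1)=\sum_{k=-n}^{n-1}\Cov_{\nu^t_{[-n,n)}}(g_1,g\circ f^k).
\]
By \eqref{limit} and \eqref{decay}, the right side converges uniformly in $t$. Thus $t\mapsto\mu^t(g_1)$ is $C^1$, with the derivative stated in Theorem \ref{main}(4). Likewise,
\[
\frac{\mathrm d}{\mathrm dt}\,\frac1n\log Z_n(\psi+tg)=\frac1n\sum_{k=0}^{n-1}\nu^t_{[-k,n-k)}(g)\longrightarrow\mu^t(g)
\]
uniformly. Integrating along the segment from $0$ to $\psi$ shows that $P^*(\psi):=\lim\frac1n\log Z_n(\psi)$ exists. It also follows that $t\mapsto P^*(\psi+tg)$ is $C^2$, with
\begin{equation}\label{deriv}
\frac{\mathrm d}{\mathrm dt}P^*(\psi+tg)=\mu^t(g).
\end{equation}

\subsection{The variational principle}

\begin{proposition}\label{vp}
Every invariant probability measure $\nu$ satisfies $h_\nu(f)+\nu(\phi)\le P^*(\psi)$. Equality holds for $\nu=\mu$.
\end{proposition}

\begin{proof}
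We first bound the volume of Bowen balls from below. Fix a small $\e>0$. The set $W^u(x,r_0/2)\cap B(x,n,\e/2)$ contains $f^{-n}W^u(f^nx,\e/(2C_0))$. By bounded distortion, its leaf volume is at least $c_\e e^{S_n\Phi^u(x)}$. For large $n$ we have $1_{B(x,n,\e/2)}\prec_{1/n}1_{B(x,n,\e)}$. By Lemma \ref{holonomy}, the function $A_{r_0}1_{B(x,n,\e)}$ is at least a constant times $e^{S_n\Phi^u(x)}$ on $B(x,n^{-\beta})$. Integrating and using (U3), we get, for $x$ in a compact set $Y$,
\begin{equation}\label{ball}
m(B(x,n,\e))\ge c_{\e,Y}\,n^{-\beta d_0}e^{S_n\Phi^u(x)}.
\end{equation}

For the inequality we may assume that $\nu$ is ergodic. Fix $h<h_\nu(f)$, $\eta>0$ and a compact $Y$ with $\nu(Y)>3/4$. For small $\e$ and large $n$, Lemma \ref{katok} gives an $(n,2\e)$-separated set of at least $e^{nh}$ points $x\in Y$ with $S_n\phi(x)\ge n(\nu(\phi)-\eta)$. Their balls $B(x,n,\e)$ are disjoint. By \eqref{ball},
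\[
Z_n\ge c_{\e,Y}\,n^{-\beta d_0}\exp\big(n(h+\nu(\phi)-\eta-\|\psi\|_\alpha\e^\alpha)\big).
\]
This proves the inequality.

We turn to $\mu$. Fix $\eta>0$ and a compact $Y$ with $\mu(Y)>1-\eta$, taking $Y=M$ in case (a). Choose $r$ so that $r\sup\|Df\|$ is much smaller than $r_0$ and than the injectivity radius of $\widetilde M\to M$ near $Y$. Let $\xi$ be a finite partition with $\mu$-null boundaries, consisting of a possibly empty atom $U\subset M\setminus Y$ and of small atoms that meet $Y$ and have diameter at most $r/4$. We also require that $\Phi^u$ oscillate by at most $\eta$ on each atom; in case (b) it is constant. We claim that
\begin{equation}\label{cyl}
m(\xi_0^{n-1}(x))\le C\exp\big(S_n\Phi^u(x)+\eta n+C_1S_n1_U(x)\big),
\end{equation}
where $C_1$ depends only on $f$.

Put $E_k=\xi_0^{n-k-1}(f^kx)$ and $V_k=\sup_y\lambda(W^u(y,r)\cap E_k)$. The set $fW^u(y,r)\cap E_{k+1}$ is covered by $e^{C_1}$ unstable balls of radius $r$. One ball is enough if $f^{k+1}x\notin U$, by the choice of $r$. Hence
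\[
V_k\le\exp\big(\Phi^u(f^kx)+\eta+C_11_U(f^{k+1}x)\big)V_{k+1}.
\]
Also $V_{n-1}\le Cr^{d_u}$, and $m(E_0)\le Cr^{-d_u}V_0$ by (U3). This proves \eqref{cyl}.

Jensen's inequality on each atom gives
\[
\sum_{E\in\xi_0^{n-1}}\nu_n(E)\log\frac{\nu_n(E)}{m(E)}\le\nu_n\Big(\log\frac{\mathrm d\nu_n}{\mathrm dm}\Big)=\nu_n(S_n\psi)-\log Z_n.
\]
Combining this with \eqref{cyl},
\[
H_{\nu_n}(\xi_0^{n-1})\ge\log Z_n-\nu_n(S_n\phi)-\eta n-C_1\nu_n(S_n1_U)-C.
\]
By \eqref{limit}, $f^k_*\nu_n\to\mu$ as $k$ and $n-k$ tend to infinity. Split $[0,n)$ into blocks of length $q$ and use subadditivity of entropy. Dividing by $n$ and passing to the limit, we obtain
\[
\tfrac1qH_\mu(\xi_0^{q-1})\ge P^*(\psi)-\mu(\phi)-(1+C_1)\eta .
\]
Let $q\to\infty$ and then $\eta\to0$.
\end{proof}

Thus $P(\phi)=P^*(\psi)$, and $\mu$ is an equilibrium state. If $\nu$ is any equilibrium state and $g\in C^\alpha$, then $P^*(\psi+tg)\ge P^*(\psi)+t\nu(g)$ for small $t$ of either sign. By \eqref{deriv}, $\nu(g)=\mu(g)$. Hence $\nu=\mu$. Parts (1) and (4) of Theorem \ref{main} are proved.

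\subsection{The Bernoulli property}

Let $\chi_1,\dots,\chi_l$ be Lipschitz functions that are bounded below by a positive constant and have sum $1$. Define a stationary process $(Y_k)$ by giving the word $(y_k)_{k\in J}$ the probability $\mu(\prod_{k\in J}\chi_{y_k}\circ f^k)$. We show that this process is very weak Bernoulli.

For a word $y$ on $[-t,0]$ and a word $z$ on $[n,n^2]$, put
\[
F_y=\prod_{k=-t}^0\chi_{y_k}\circ f^k\in\P(C),\qquad G_z=\prod_{k=n}^{n^2}\chi_{z_k}\circ f^{k-n}\in\F(Cn^2).
\]
Here $C$ depends on the $\chi_i$ but not on $t$. Note that $\sum_yF_y=\sum_zG_z=1$. Let $\rho=\min(1,T/\omega)$, where $T$ is large; its logarithm is Lipschitz. For $I=[-j,2n^2)$ with $j\ge n$, \eqref{cov2} gives
\[
\sum_{y,z}|\Cov_I(\rho F_y,(\rho G_z)\circ f^n)|\le n^{-p}T^2.
\]
Removing the factors $\rho$ changes this sum by at most
\[
2\nu_I(1-\rho)+2\nu_I(1-\rho\circ f^n)=4\mu(1-\rho)+O(n^{1-p}).
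\]

For any nonempty set $\mathcal E$ of pairs $(y,z)$, the function $\big(\sum_{\mathcal E}F_y\cdot G_z\circ f^n\big)\circ f^{-n^2}$ lies in $\P(C)$ and is at most $1$. By Lemma \ref{boundary}(1), moving the right endpoint of $I$ further to the right changes the joint law of $(y,z)$ by $O(n^{1-p})$ in total variation. Let both endpoints tend to infinity. We obtain
\[
\limsup_{n\to\infty}\ \sup_t\sum_{y,z}|\Cov_\mu(F_y,G_z\circ f^n)|\le4\mu(1-\rho).
\]
The right side tends to $0$ as $T\to\infty$. The times in $[1,n)$ form a vanishing fraction of $[1,n^2]$. Hence the mean $\bar d$-distance between the law of $(Y_1,\dots,Y_{n^2})$ and its conditional law given $(Y_{-t},\dots,Y_0)$ tends to $0$, uniformly in $t$. This is the very weak Bernoulli property.

The indicator functions of any finite measurable partition can be approximated in $L^1(\mu)$ by such families $\chi_i$. The process of the partition is then a $\bar d$-limit of the corresponding processes $(Y_k)$. By Ornstein theory \cite{Or74,Sh96}, very weak Bernoulli processes form a $\bar d$-closed class and are isomorphic to Bernoulli shifts. The system $(f,\mu)$ is mixing and has finite entropy, so it has a finite generator. Theorem \ref{main}(2) follows.

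\subsection{The central limit theorem}

Let $\mu(g)=0$ and $\Lambda_n(t)=\log\nu_n(e^{tS_ng})$. By \eqref{limit}, $\Lambda_n'(0)=O(1)$. The second derivative $\Lambda_n''(t)$ is the variance of $S_ng$ under $\nu_n^t$. By \eqref{limit} and \eqref{decay}, $\Lambda_n''(t)/n$ converges uniformly near $0$ to the continuous function $v(t)=\sum_k\Cov_{\mu^t}(g,g\circ f^k)$. So $\Lambda_n(t/\sqrt n)\to v(0)t^2/2$, and the law of $S_ng/\sqrt n$ under $\nu_n$ converges to $\mathcal N(0,v(0))$.

To pass to $\mu$, put $\ell=\lceil n^{1/4}\rceil$ and $\Sigma=n^{-1/2}\sum_{\ell\le k<n-\ell}g\circ f^k$. This differs from $S_ng/\sqrt n$ by $O(n^{-1/4})$. For Lipschitz $\Psi:\mathbb R\to[1,2]$ and large $n$,
\[
\Psi(\Sigma)\circ f^{-\ell}\in\F(Cn)\subset\F(\ell^p),\qquad\Psi(\Sigma)\circ f^{-(n-\ell)}\in\P(C).
\]
Apply Lemma \ref{boundary}(2) and then Lemma \ref{boundary}(1), with $\ell$ in place of $n$. This gives $\nu_n(\Psi(\Sigma))-\mu(\Psi(\Sigma))\to0$, and completes the proof of Theorem \ref{main}.\qed

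\section{Generating the equilibrium state from each unstable disk}\label{secdisks}

\begin{proof}[Proof of Theorem \ref{disks}]
Take $p=4B_1/\alpha+5$ and $c'=c/(4B_1+5)$. Then $\osc\psi<c\alpha/p$, so the preceding sections apply.

Let $\vartheta\ge0$ be a nonzero function on a leaf that is either the indicator of $W^u(x,r)$ or Lipschitz with compact support. Constants may now depend on $\vartheta$. Put $s=n^{-2/\alpha}$. Let $\vartheta_+(y)$ and $\vartheta_-(y)$ be the supremum and infimum of $\vartheta$ on $W^u(y,s)$. Since the leaves have bounded curvature, $\lambda(\vartheta_\pm)=\lambda(\vartheta)+O(s)$. For $G\ge0$, Fubini's theorem gives
\[
\lambda(\vartheta_-A_sG)\lesssim\lambda(\vartheta G)\lesssim\lambda(\vartheta_+A_sG).
\]
Let $u^\pm=(\vartheta_\pm\lambda)^\pm$ be the functions of Lemma \ref{smoothing}. The kernel $k_*$ is bounded when one of its variables lies in a compact set, so
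\[
u^-\le u^+,\qquad m(u^\pm)=\lambda(\vartheta)+O(n^{-2}),\qquad\|u^\pm\|_\alpha\le Cs^{-B_1}=Cn^{(p-5)/2}.
\]
By Lemma \ref{compare}, $\nu_n(u^-)\ge(CK)^{-1}$ and $\nu_n(u^+-u^-)\le CKn^{-2}$. In particular, $\nu_n(u^+)=(1+O(1/n))\nu_n(u^-)$.

Let $g\ge1$, $\|g\|_\alpha\le3$ and $0\le k\le n\le n'\le2n$. The function $G=w_{[0,n')}\cdot g\circ f^k$ satisfies $G\prec_s(1+C/n)G$. Lemma \ref{smoothing} therefore gives
\begin{equation}\label{disk}
\Big(1-\frac Cn\Big)\nu_{n'}(u^-\cdot g\circ f^k)\le\frac{\lambda(\vartheta G)}{Z_{n'}}\le\Big(1+\frac Cn\Big)\nu_{n'}(u^+\cdot g\circ f^k).
\end{equation}

For (1), take $n'=n$ and $\sqrt n\le k\le n-\sqrt n$. By \eqref{decay} and \eqref{limit},
\[
\nu_n(u^\pm\cdot g\circ f^k)=\nu_n(u^\pm)\big(\mu(g)+O(n^{-2})\big)+O(n^{-2}).
\]
So the middle term of \eqref{disk} equals $(1+O(1/n))\nu_n(u^-)\mu(g)$. Dividing by the same formula for $g=1$ gives $f^k_*\lambda_n(g)=\mu(g)+O(1/n)$. The statement for general $g$ follows by linearity.

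For (2), put $T_n(\vartheta)=Z_n^{-1}\lambda(\vartheta e^{S_n\psi})$ and take $g=1$ in \eqref{disk}. Lemma \ref{boundary}(1) gives $\nu_{n'}(u^\pm)=\nu_n(u^\pm)+O(n^{-2})$. Hence
\[
T_{n'}(\vartheta)=(1+O(1/n))T_n(\vartheta)\qquad(n\le n'\le2n).
\]
Summing over dyadic scales shows that $\log T_n(\vartheta)$ converges. The limits of $T_n$ thus define a fully supported Radon measure $\mu^u_x$ on each leaf. The convergence is uniform over functions $\vartheta$ with bounded Lipschitz norm and integral bounded below, supported in unstable balls of bounded radius with centers in a compact set. Each $T_n$ is a continuous family of leaf measures, so the limit family is continuous.

Finally, a change of variables gives
\[
Z_nT_n(\vartheta)=Z_{n+1}T_{n+1}(e^{-\phi}\,\vartheta\circ f).
\]
It follows that $Z_{n+1}/Z_n$ converges, necessarily to $e^{P(\phi)}$, and that $\mu^u_{fx}=f_*(e^{P(\phi)-\phi}\mu^u_x)$.
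\end{proof}

\section{Applications}\label{secapp}

\subsection{Proof of Theorem \ref{homog}}

In the right-invariant trivialization, the derivative of an affine map is the constant linear map $\Ad g_0\circ D\Theta$. Let $E^u$ be the sum of its generalized eigenspaces with eigenvalues of modulus greater than $1$, and let $E^{cs}$ be the sum of the others. The Jordan form gives the bounds in {\bf (C2)}, and $\Phi^u$ is constant. In case (1), $E^u\ne0$ by ergodicity and Kronecker's theorem. In case (2), $E^u\ne0$ because $\det\Ad g_0=1$.

It remains to check {\bf (C3)}. Ergodic automorphisms of tori and compact nilmanifolds have exponential decay of correlations for H\"older functions \cite{Li82,GS14}. In case (2), the representation of $\G$ on the functions of mean zero in $L^2(\G/\Gamma)$ has a strong spectral gap; see the introduction of \cite{KS09}. By \cite[\S3]{KM99}, there are then $\ell,\gamma'>0$ such that
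\[
\Big|\int u(x)v(gx)\rd m(x)-m(u)m(v)\Big|\le C\|\Ad g\|^{-\gamma'}\S_\ell(u)\S_\ell(v)\qquad(g\in\G),
\]
where $\S_\ell$ is the $L^2$ Sobolev norm of order $\ell$. The norm $\|\Ad g_0^n\|$ grows exponentially. In both cases Lemma \ref{mixlemma} gives {\bf (C3)}, and Theorem \ref{main} applies with $p=5$.\qed

\subsection{Flows}

Let $f_t$ be a homogeneous flow whose time-one map is as in Theorem \ref{homog}(2). For example, $f_t$ may be any nontrivial diagonal flow on $\mathrm{SL}_d(\mathbb R)/\mathrm{SL}_d(\mathbb Z)$. If $\phi\in C^\alpha$ and $\osc\phi<c\alpha$, then the same holds for $\phi_1=\int_0^1\phi\circ f_t\rd t$. Each $\phi_1\circ f_t$ is cohomologous to $\phi_1$ over $f_1$, so the unique equilibrium state of $(f_1,\phi_1)$ is invariant under the flow. It is therefore the unique equilibrium state of the flow for $\phi$.

\end{document}
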